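\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\renewcommand{\thethm}{\thesection.\Alph{thm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\epsilon}
\newcommand{\omstd}{\omega_{std}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{Symplectic packing in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove strong packing stability for every compact connected symplectic manifold, of any dimension, closed or with smooth boundary: volume is the only obstruction to packing it by sufficiently small balls or ellipsoids, equal or not. As a corollary, every such manifold has a full packing by $N$ equal balls for all large $N$.
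\end{abstract}

\section{Introduction}

Let $(M^{2n},\Om)$ be a compact connected symplectic manifold whose boundary is smooth and possibly empty. The {\em size} of the ellipsoid
$$E(a_0,\dots,a_{n-1})=\Big\{z\in\CC^n \Bigm| \sum_j \pi|z_j|^2/a_j\le 1\Big\}$$
is $\max_j a_j$. The ball of capacity $a$ is $B(a)=E(a,\dots,a)$. A {\em packing} of $M$ by finitely many ellipsoids is a symplectic embedding of their disjoint union into the interior of $M$. We say that $M$ has a {\em full packing} by $N$ equal balls if such packings cover a proportion of $\Vol M$ arbitrarily close to $1$.

Obstructions to full packing were found by Gromov~\cite{Gr} and by McDuff and Polterovich~\cite{MP}. Biran~\cite{Bi1} showed that they disappear for small balls when $M$ is a closed 4-manifold which is not of Seiberg--Witten simple type and satisfies a homological condition $d_\Om>0$. In dimension four this phenomenon, now called {\em packing stability}, was extended to closed rational manifolds by Biran~\cite{Bi2}, to all closed manifolds by Buse, Hind and Opshtein~\cite{BHO}, and to compact manifolds with smooth boundary by Edtmair~\cite{Ed}.

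Less is known in higher dimensions. Buse and Hind~\cite{BH1,BH2} proved stability for equal balls in ellipsoids and in closed manifolds with rational symplectic class. A recent preprint of OpenAI~\cite{OA} solves the ball packing problem when the target is a ball. Closed irrational manifolds and general manifolds with boundary were left open (see~\cite[\S1.1]{Ed}, and~\cite{Sch} for background). For unequal balls the question was open even for closed rational manifolds~\cite{BHO}. In this paper we settle all these cases.

We use two ideas from recent work. From Edtmair~\cite{Ed} we take the use of Banyaga's theorem to cut up the region under the graph of a Hamiltonian, and the use of ribbons to join pieces. From~\cite{OA} we take a method of packing a fibration over a surface with a handle; we include its proof. The main new ingredients are a stability theorem for the region under an arbitrary nonnegative Hamiltonian raised by an arbitrarily small constant, a stability theorem for thin layers along hypersurfaces, and a tiling of $M$ by such layers, obtained from Asimov's round handles.

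\section{Main results}

\begin{dfn}
A symplectic manifold $X$ of finite volume is {\em $\delta$-stable} if it can be packed by every finite collection of ellipsoids of size at most $\delta$ and of total volume less than $\Vol X$. It is {\em stable} if this holds for some $\delta>0$. A family of manifolds is {\em uniformly stable} if one $\delta>0$ works for all its members.
\end{dfn}

\begin{thm}\label{main}
Every compact connected symplectic manifold $(M^{2n},\Om)$, closed or with smooth boundary, is stable.
\end{thm}

The proof is given in section~\ref{sec-proof}. Nothing is assumed about the dimension, the class $[\Om]$, or the dynamics on the boundary. Following~\cite{Bi1}, let the {\em packing number} $P_{(M,\Om)}$ be the least $N_0$ such that $M$ has a full packing by $N$ equal balls for every $N\ge N_0$. Since $\Vol B(a)=a^n/n!$, we obtain:

\begin{cor}
The packing number of every compact connected symplectic manifold is finite. If $M$ is $\delta$-stable, then $P_{(M,\Om)}\le\lceil n!\Vol M/\delta^n\rceil$.
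\end{cor}

\begin{rem}
1) The theorem is new for $n\ge3$. For $n=2$ it can be deduced from~\cite{Ed}; our proof covers that case as well.\\
2) Some regularity of the boundary is needed, at least in dimension four. Stability fails there for certain open manifolds of finite volume~\cite{CH}, and for a domain whose boundary is $C^{1,\alpha}$ for every $\alpha<1$~\cite{Ed}.\\
3) The proof uses Baire's theorem and gives no value of $\delta$ in general. Some explicit values appear in section~\ref{sec-ex}.\\
4) We do not prove that a {\em single} long ellipsoid fills $M$. That is known for $n=2$~\cite{Ed} and for closed rational manifolds~\cite{BH2}.
\end{rem}

\section{Gluing and subgraphs}

The case $n=1$ is elementary, so from now on $n=m+1\ge2$. We write $Y\preceq X$ if $\Vol Y=\Vol X$ and every compact subset of the interior of $Y$ embeds symplectically into the interior of $X$. This relation is transitive, and it passes $\delta$-stability from $Y$ to $X$.

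A decomposition $\coprod_{i=1}^k X_i\preceq X$ is {\em adjustable} if it lies in a family of such decompositions in which the volumes $v_i=\Vol X_i$ can be changed arbitrarily by amounts less than some $\gamma>0$, subject only to keeping their sum.

\begin{lem}\label{glue}
If all the pieces occurring in such a family are $\delta$-stable, then $X$ is $\delta'$-stable for every $\delta'\le\delta$ with $\Vol B(\delta')<\gamma/4$.
\end{lem}

\begin{proof}
List the given ellipsoids, and add more until the total volume is within $\gamma/4$ of $\Vol X$. For $i<k$, cut the list after the last partial sum of volumes not exceeding $v_1+\dots+v_i$. The volume of the $i$-th group is then within $\gamma/4$ of $v_i$. Choose the decomposition in which all pieces exceed the volumes of their groups by the same amount.
\end{proof}

Put $\mu_j=\pi|z_j|^2$. Functions of $\mu=(\mu_1,\dots,\mu_m)$ on $\CC^m$ are called {\em toric}. A {\em toric domain} in $\CC^n$ is the preimage under $(\mu_0,\mu)$ of a bounded set $\Delta\subset\RR^n_{\ge0}$ which is closed under decreasing coordinates. It is {\em convex} if $\Delta$ is. The next lemma is Traynor's trick~\cite{Tr}.

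\begin{lem}\label{traynor}
For $0\le j\le m$ let $A^j_\tau$ be an increasing family of simply connected open surfaces, where $A^j_\tau$ has area at least $\tau$. Then every compact subset of the interior of the toric domain over $\Delta$ embeds symplectically into $\bigcup_{\tau\in\Delta}\prod_j A^j_{\tau_j}$.
\end{lem}

\begin{proof}
For small $\eta$ choose nested closed discs in $A^j_\eta\subset A^j_{2\eta}\subset\cdots$ of areas $\eta/2,3\eta/2,\dots$. Map the round discs of these areas onto them by one area preserving embedding. It sends $z_j$ into $A^j_{\mu_j+2\eta}$. Take the product of these embeddings.
\end{proof}

For $B\subset\CC^m$ and a function $F\ge0$ on $[0,1]\times B$, the {\em subgraph} of $F$ is
$$X_B(F)=\{(s,t,x)\in(0,1)\times\RR\times B\mid 0<t<F(s,x)\},$$
with the form $dt\wedge ds+\omstd$. The characteristics of the graph of $F$ project to the orbits of its Hamiltonian flow $\phi^s_F$. The flow $\phi_F^s\phi_G^s$ is generated by $F\#G=F+G\circ(\phi^s_F)^{-1}$, which is $F+G$ for toric functions.

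Let $F$ be toric and nonincreasing in each $\mu_j$ on a polydisc $P$. By Lemma~\ref{traynor}, $X_P(F)$ and the toric domain $\{\mu_0<F\}$ are $\preceq$ each other. Moreover,
\begin{equation}\label{annuli}
X_P(F)\preceq X_B(F)
\end{equation}
if $B$ is a product of annuli or annular sectors with the same areas as the factors of $P$. On $B$ we read $\mu_j$ as the area measured from either circular side of the $j$-th factor.

\begin{lem}\label{layer}
Assume that the flows below preserve $B$.\\
1) The region between the graphs of $F$ and $F\#G$ is symplectomorphic to $X_B(G)$. Hence $X_B(F)\sqcup X_B(G)\preceq X_B(F\#G)$ for $F,G\ge0$.\\
2) Let $F_\tau$ be a smooth family with $\partial_\tau F_\tau$ compactly supported in the connected open set $B$, and with $\phi^1_{F_\tau}$ independent of $\tau$. Then the graphs of the $F_\tau$ are carried to each other by a Hamiltonian isotopy, supported at each time as close to the moving graph as we please. If all $F_\tau$ are positive, then $X_B(F_0)\cong X_B(F_1)$.
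\end{lem}

\begin{proof}
1) Use the symplectomorphism $(s,t,x)\mapsto(s,t+F(s,\phi_F^sx),\phi_F^sx)$.

2) The function $\int_0^1\partial_\tau F_\tau(s,\phi^s_{F_\tau}x)\,ds$ has compact support and generates a constant path, so it vanishes. Thus $\partial_\tau F_\tau$ is the derivative, along the characteristics of the graph, of a function vanishing at $s=0,1$. Extend this function independently of $t$ and cut it off near the graph. With the appropriate sign, it generates the isotopy.
\end{proof}

The {\em tent} of $E(a_0,\dots,a_m)$ is the convex function $a_0\max(0,1-\sum_{j\ge1}\mu_j/a_j)$. Let $h$ be the sum of the tents of ellipsoids $E_i$. Part 1, applied to smooth approximations, gives for every continuous toric $K$
\begin{equation}\label{tents}
\textstyle\coprod E_i\preceq\{0<s<1,\ K-h<t<K\}.
\end{equation}

\section{Convex toric domains}

In dimension four we use the following variant of the estimate in~\cite{Bi1}.

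\begin{prop}\label{dim4}
A convex toric domain $Y\subset B^4(b)$ of volume $v$ is $\frac{v}{4b}$-stable.
\end{prop}

\begin{proof}
By approximation we may assume that $Y$ and the ellipsoids are rational, that the sizes are less than $v/3b$, and that $b$ is minimal. Then $Y$ has a finite weight sequence $(b;b_j)$. The open balls $B(b_j)$ pack $B(b)$, and $\sum b_j^2=b^2-2v$. By~\eqref{tents} it is enough to embed the interior of the concave toric domain $\{\mu_0<h\}$, whose weights $w_i$ are less than $v/3b$. By~\cite[Theorem 2.1]{CG} this is possible if the open balls $B(b_j)$ and $B(w_i)$ together pack $B(b)$.

Given the volume inequality, the criterion for that is $\sum m_jb_j+\sum n_iw_i\le db$ for all exceptional classes $(d;m_j,n_i)$ with $d>0$ (see~\cite{MP,Bi1} and~\cite[\S1.2]{MS}). These classes have nonnegative entries and satisfy
$$\textstyle\sum m_j^2+\sum n_i^2=d^2+1,\qquad \sum m_j+\sum n_i=3d-1.$$
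If all $n_i$ vanish, the criterion holds because the $B(b_j)$ pack $B(b)$. Otherwise $\sum m_j^2\le d^2$, so $\sum m_jb_j\le d\sqrt{b^2-2v}\le db-dv/b$, while $\sum n_iw_i\le dv/b$.
\end{proof}

In higher dimensions we need the comparison lemma of~\cite[\S2]{OA}. The proof below follows that paper.

\begin{lem}\label{compare}
Let $\Pi\subset\RR^m_{\ge0}$ be a compact convex polytope closed under decreasing coordinates, and let $V=\mu^{-1}(\Pi)$. Let $f>0$ be concave and $h\ge0$ convex, both continuous on $\Pi$. Assume that $h=0$ outside $\frac12\Pi$ and that $\int h<\int f$. Then there are a smooth toric function $K$ and a Hamiltonian isotopy, tangent to the faces of $V$, whose end $\psi$ satisfies
$$K\circ\psi^{-1}+h<K+f\quad\text{on }V.$$
\end{lem}

\begin{proof}
For a continuous concave function $u$ on $\Pi$, let $\mathcal R_ju$ be its nonincreasing rearrangement in the variable $\mu_j$. It is again continuous and concave, and it has the same distribution as $u$. The operator $\mathcal R_j$ does not increase uniform distances. Put $\mathcal R=\mathcal R_m\cdots\mathcal R_1$. Then $\mathcal Ru$ attains its maximum at $0$.

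We claim that for every $\eta>0$ there is an isotopy as in the statement whose end satisfies $u\circ\psi\ge\mathcal R_ju-\eta$. Let $\nu$ denote the other moments, and let $[0,q(\nu)]$ be the slice of $\Pi$. Fix a small $\eta'$. Over the convex set $\{q\ge\eta'\}$ choose a smooth positive $q'$ with $q-\eta'<q'<q$. Choose also a fine grid $0<\theta_1<\dots<\theta_l<1$. The sets
$$\{x\in(0,q')\mid u(x,\nu)>\mathcal R_ju(\theta_iq',\nu)-\eta/2\}$$
are nested intervals of lengths greater than $\theta_iq'$. In the corresponding slit annuli choose nested closed discs of areas $\theta_iq'$, smoothly in $\nu$. Rounded rectangles in action-angle coordinates will do, since their centres are subject only to convex conditions.

Moser's method gives compactly supported Hamiltonians on the disc of area $q'$, smooth in $\nu$, whose flows take the round discs onto the chosen ones. Run these flows for a time which is $1$ where $q\ge2\eta'$ and $0$ near $\{q\le\eta'\}$. Regarded as functions on $\CC^m$, the Hamiltonians preserve $\nu$ and vanish near the faces involving $\mu_j$. The claim follows from uniform continuity. Indeed, $u$ is nearly constant on short slices, and $\mathcal R_ju$ is nearly minimal outside the last disc. By composition, the claim also holds for $\mathcal R$.

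Now take $0<\eta<\min f$ so small that $g=f-h-\eta$ has $\int g\ge0$. For $0<\eps<1$, let $K$ be the fixed point of the contraction $K\mapsto(1-\eps)\mathcal R(K+g)$. Then $\int K\ge0$ and $K(0)=\max K$.

Suppose that $\min K<0$. Then $\min(K+g)<\min K$, so $K+g$ attains its minimum at a point $x$ with $g(x)<0$. Thus $x\in\frac12\Pi$ and $K(x)<\min K+\max h$. Concavity gives $K(x)\ge\frac12(\max K+\min K)\ge\frac12\min K$. So in all cases $\min K\ge-2\max h$.

For small $\eps$ it follows that $K\le\mathcal R(K+g)+\eta/2$, and the claim gives $K\le(K+f-h)\circ\psi-\eta/4$. Finally, approximate $K$ by a smooth toric function.
\end{proof}

\begin{prop}\label{convex}
Let $n\ge3$. Let $Z$ be a convex toric domain which is invariant under $U(2)$ acting on two of the coordinates, and which contains $B(\varrho)$. Then $Z$ is $\varrho/7$-stable.
\end{prop}

\begin{proof}
Write $Z=\{(w,z)\in\CC^2\times\CC^{n-2}\mid\pi|w|^2<r(\nu)\}$, where $\nu=(\mu_2,\dots,\mu_m)$ are the moments of $z$ and $r$ is concave. Shrinking $Z$ slightly, we may take $r$ smooth.

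\step{Step 1: finding a handle.}
Let $C\subset\CC P^2$ be the Fermat cubic, with lines of area $1$. By Biran's decomposition theorem~\cite{Bi3}, the standard symplectic disc bundle over $C$, with fibres of area $1/3$, embeds into $\CC P^2$ with full volume. The construction is equivariant for the group $\ZZ/3$ acting on the last homogeneous coordinate. This group fixes the line $L$ at infinity, and has no fixed point in the bundle over $C\setminus L$. So that part of the bundle lies in the ball $\CC P^2\setminus L$ (compare~\cite{OS}).

Let $S\subset C\setminus L$ be a compact surface of genus one, with connected boundary and area close to $3$. Trivializing the bundle, we get an embedding $j(p,\zeta)$ of $S\times\{\mu_1<1/3\}$ into the unit ball, where $\mu_1=\pi|\zeta|^2$. The radial Liouville form pulls back to
$$\lambda_\zeta+(1-3\mu_1)\alpha+\alpha'+dG.$$
Here $\lambda_\zeta$ is the radial Liouville form of the disc, $\alpha$ and $\alpha'$ are forms on $S$, $d\alpha$ is the area form, and $d\alpha'=0$.

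The map $(p,\zeta,z)\mapsto(\sqrt r\,j(p,\zeta/\sqrt r),z)$ goes into $Z$. It pulls back the Liouville form to $\lambda_\zeta+\lambda_z+(r-3\mu_1)\alpha+r\alpha'+r\,d\tilde G$, where $\tilde G=G(p,\zeta/\sqrt r)$. Rotating $z$ by the flow of $r(\nu)$ for time $\pm\tilde G$ removes the last term, up to an exact form.

Take a polytope $\Pi$ nearly filling $\{3\mu_1<r(\nu)\}$, and rescale $\alpha$ so that $\int_Sd\alpha=1$. We have embedded
$$\big(S\times V,\ \omstd+d(f\alpha+r\alpha')\big)$$
into $Z$, where $f>0$ is concave and $\int_\Pi f$ is as close to $\Vol Z$ as we like. The sum $h$ of the tents of the given ellipsoids vanishes outside $\frac12\Pi$. Let $K$ and $\psi$ be as in Lemma~\ref{compare}. For small $\eps$ its inequality still holds with $f$ replaced by $f'=(1-\eps)(f-\eps)>0$.

\step{Step 2: using the handle, as in \cite[\S3]{OA}.}
Let $\mathcal A$ be a 1-form on $S$ with values in functions on $V$. The form $\omstd+d\mathcal A$ is symplectic if the curvature of $\mathcal A$ is positive. If we deform $\mathcal A$ through such forms, keeping it fixed near $\partial S$, then Moser's vector field is horizontal. So the symplectomorphism type of $S\times V$ does not change, provided that the flows of all values of $\mathcal A$ are tangent to the faces of $V$. We make three such deformations.

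View $S$ as the torus with coordinates $(\sigma,\tau)\in\RR^2/\ZZ^2$, minus a small disc in $\{2/3<\tau<1\}$. Let $\xi=\xi(\sigma)d\sigma$ be a bump form of integral $1$ which vanishes near the disc. Let $\chi(\tau)$ increase from $0$ to $1$ on $[1/3,2/3]$. Orient $S$ so that $d\chi\wedge\xi\ge0$. There are forms $\alpha_1,\alpha_1'$, equal to $\alpha,\alpha'$ near $\partial S$, such that
$$d\alpha_1\ge0,\quad d\alpha_1'=0,\qquad\text{and}\qquad \alpha_1=(1-\eps)\chi\xi,\quad\alpha_1'=0\quad\text{for }0\le\tau\le2/3.$$

First, deform $\mathcal A$ linearly to $(f-\eps)\alpha_1+\eps\alpha+r\alpha_1'$. All coefficients are toric, so the curvature stays positive. Second, over $0<\tau<1/3$ switch on a term $G_\tau d\tau$ whose parallel transport $\psi_\tau$ runs from the identity to $\psi$. This does not change the curvature. Third, switch on $\kappa K_\tau\xi$ for $0\le\kappa\le1$, where
$$K_\tau=K\circ\psi_\tau^{-1}\ \ (\tau\le1/3),\qquad K_\tau=(1-\chi)K\circ\psi^{-1}+\chi K\ \ (\tau\ge1/3).$$
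The curvature changes only on the square where $d\chi\wedge\xi\ne0$. There it becomes
$$\eps\,d\alpha+\big(f'+\kappa(K-K\circ\psi^{-1})\big)\,d\chi\wedge\xi>0.$$

Over this square use the coordinate $s=\int\xi$. The final form is $dt\wedge ds+\omstd$, with
$$t=(1-\chi)K\circ\psi^{-1}+\chi(K+f')+k(s,\chi).$$
The function $k$ comes from $\eps\,d\alpha$; it increases in $\chi$, and we normalize it by $k(s,1)=0$. Hence $Z$ contains a copy of $\{K\circ\psi^{-1}<t<K+f'\}$, and so of $\{K+f'-h<t<K+f'\}$. Now apply~\eqref{tents} to slightly enlarged ellipsoids.
\end{proof}

\begin{cor}\label{linear}
Fix a polydisc $P$, an index $j$ and $\kappa\in\RR$. The subgraphs $X_P(a+\kappa\mu_j)$, for all $a$ such that $a+\kappa\mu_j\ge1$ on $P$, are uniformly stable.
\end{cor}

\begin{proof}
By~\eqref{annuli} we may assume $\kappa\le0$. The corresponding toric domain is $Y\times P'$, where $Y\subset\CC^2$ lies over a trapezoid and $P'$ is a polydisc. The ratio $v/b$ of $Y$ is bounded below, so Proposition~\ref{dim4} settles the case $n=2$. For $n\ge3$ it gives $\coprod B^4(r_i)\preceq Y$ whenever the $r_i$ lie in a fixed small interval and the volumes match. Apply Proposition~\ref{convex} to the pieces $B^4(r_i)\times P'$, and use Lemma~\ref{glue}.
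\end{proof}

\section{Subgraphs of Hamiltonians}\label{sec-sub}

Let $P\subset\CC^m$ be an open polydisc. For compact $C\subset P$, let $\mathcal H_C$ be the Fr\'echet space of smooth functions on $[0,1]\times P$ supported in $[0,1]\times C$. We need the following theorem.

\begin{thm}[Banyaga~\cite{Ba}]
Consider the compactly supported Hamiltonian isotopies of $P$ whose Hamiltonians have zero integral over $[0,1]\times P$. The group $\tilde G$ of their homotopy classes with fixed ends is perfect, and the group $G$ of their time-one maps is simple.
\end{thm}

\begin{lem}\label{large}
1) There are $N$ and a neighbourhood $\mathcal U$ of $0$ in $\mathcal H_C$ such that the subgraphs $X_P(a+H)$, for $a>N$ and $H\in\mathcal U$, are uniformly stable.\\
2) Let $\Pi\subset\RR^m_{\ge0}$ be a closed box, $B=\mu^{-1}(\operatorname{int}\Pi)$, and $\mathcal B\subset C^\infty(\Pi)$ a bounded set. There is $N$ such that the subgraphs $X_B(a+h)$, for $a>N$ and $h\in\mathcal B$, are uniformly stable.
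\end{lem}

\begin{proof}
{\bf Step 1: a single $H$ with $\int H=0$.}
The idea of this step is Edtmair's~\cite{Ed}. Let $R^s$ be the flow of $\ell=\mu_1/2$. Consider the paths $(kR^sk^{-1})(k'R^{-s}k'^{-1})$, where $k,k'$ are compactly supported Hamiltonian diffeomorphisms. Their classes lie in $\tilde G$, and form a set closed under inversion and conjugation. The normal subgroup which they generate has nontrivial image in $G$, so it surjects onto $G$. The kernel of $\tilde G\to G$ is central and $\tilde G$ is perfect, so this subgroup is $\tilde G$.

Thus $H$ can be deformed, with fixed time-one map, to a finite $\#$-product of functions $\pm\ell\circ k_i^{-1}$. For all large $a$, Lemma~\ref{layer} gives
$$\textstyle\coprod_i X_P(a_i\pm\ell)\preceq X_P(a+H)$$
for all sufficiently large $a_i$ with sum $a$. By Corollary~\ref{linear} and Lemma~\ref{glue}, the $X_P(a+H)$ are uniformly stable for large $a$.

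\step{Step 2: part 1 for $\int H=0$.}
Let $W_N$ be the set of $H\in\mathcal H_C$ with $\int H=0$ and $|H|\le N$, such that $X_P(a+H)$ is $1/N$-stable for all $a>N$. It is closed, since $\|H-H'\|_\infty<\eps$ implies $X_P(a-\eps+H')\subset X_P(a+H)$. By Step 1 and Baire's theorem, some $W_N$ contains a neighbourhood of some $H_0$ in the space of functions with zero integral. Let $\bar H_0$ generate the inverse flow. For $H$ near $0$ we have $H\#H_0\in W_N$, and
$$X_P(a_1+H\#H_0)\sqcup X_P(a_2+\bar H_0)\preceq X_P(a_1+a_2+H).$$
Apply Step 1 to $\bar H_0$, and use Lemma~\ref{glue}.

\step{Step 3: part 2.}
We may assume $\int h=0$. Use a partition of unity, and correct the integrals by multiples of a bump near the centre of $\Pi$. This writes $h=\sum h_v$, a sum over the vertices $v$ of $\Pi$. Each $h_v$ has zero integral, vanishes near the facets not containing $v$, and stays in a bounded set.

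Let $\ell_v$ be an affine function which decreases with slope $\kappa$ along each edge leaving $v$, where $\kappa$ exceeds all first derivatives of all the $h_v$. The sum of the $\ell_v$ is constant. By Lemma~\ref{layer}, $X_B(a+h)$ splits into the pieces $X_B(a_v+\ell_v+h_v)$. By~\eqref{annuli} we may replace $B$ in the $v$-th piece by a polydisc centred at $v$. On that polydisc $h_v$ is compactly supported.

Split the piece further into $m$ subgraphs of functions $a'-\kappa\mu_j$ and $J$ subgraphs of functions $a'+h_v/J$. For large $J$, all these are covered by Corollary~\ref{linear} and Step 2. Varying the constants makes the decomposition adjustable.

\step{Step 4: part 1 in general.}
Fix a compactly supported toric $\beta$ with $\int\beta=1$, and put $e=\int H$. Then $H=H'\#e\beta$, where $H'=H\#(-e\beta)$ is small and has zero integral. Apply Steps 2 and 3 to the two factors.
\end{proof}

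In the rest of this section, ``near'' refers to the topology of $\mathcal H_C$ for an arbitrary fixed $C$.

\begin{lem}\label{small}
For every $c>0$, the subgraphs $X_P(c'+H)$ with $(c',H)$ near $(c,0)$ are uniformly stable.
\end{lem}

\begin{proof}
Identify each factor of $P$ with a square. Take a grid of small mesh $r$, and its $J=2m+1$ translates by multiples of $r/J$ along the diagonal. The open boxes of these $J$ grids cover $P$. Up to scale they have finitely many shapes, and each is symplectomorphic to a polydisc. Let $\chi_1,\dots,\chi_J$ be a partition of unity on $C$, with $\chi_j$ supported in the open boxes of the $j$-th grid and of fixed shape after rescaling.

Cut the subgraph along the graphs of
$$F_j=jc'/J+(\chi_1+\dots+\chi_j)H+b_j,\qquad b_0=b_J=0.$$
Here $b_j$ is a small linear combination of bumps, one in each nonempty intersection of a box of grid $j$ with a box of grid $j+1$. By Lemma~\ref{layer}, the $j$-th layer is the subgraph of $c'/J$ plus a small function supported in the open boxes of grid $j$. Cut it along that grid.

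Rescaling $x$ by $1/r$ and $t$ by $1/r^2$ turns the constant into $c'/(Jr^2)$. So Lemma~\ref{large}(1) applies to all pieces, if we first take $r$ small and then $H$ and the $b_j$ small. The intersection graph of the boxes is connected, so the coefficients in the $b_j$ make the decomposition adjustable.
\end{proof}

\begin{lem}\label{toric}
Let $F$ be a smooth positive toric function on $\bar P$. The subgraphs of toric functions $C^\infty$-close to $F$ are uniformly stable.
\end{lem}

\begin{proof}
Fix $0<c<\min F$, and cut the moment box into $k^m$ equal boxes. Let $b$ be a small linear combination of toric bumps, one in each box. Split $X_P(F)$ into $X_P(c+b)$ and the subgraphs of $F-c-b$ over the boxes. The first piece is covered by Lemma~\ref{small}. Rescale $\mu$ and $t$ by $k$ in the other pieces. Each becomes the subgraph of a constant of order $k$ plus a function in a fixed bounded set. For large $k$, Lemma~\ref{large}(2) applies. The coefficients in $b$ give adjustability.
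\end{proof}

\begin{prop}\label{lens}
Let $H\in\mathcal H_C$ be nonnegative and let $c>0$. The subgraphs $X_P(c'+H')$ with $(c',H')$ near $(c,H)$ are uniformly stable.
\end{prop}

\begin{proof}
Let $\mathcal G$ be the set of compactly supported $H\ge0$ such that, for every $c>0$, the $X_P(c'+H)$ with $c'$ near $c$ are uniformly stable. By Lemmas~\ref{layer} and~\ref{glue}, $\mathcal G$ is closed under $\#$. If $H\in\mathcal G$ and $H'$ is near $H$, then $H'=H\#E$ with $E$ small. So Lemma~\ref{small} gives the conclusion of the proposition for every $H\in\mathcal G$. For the same reason $\mathcal G$ is closed under limits in any $\mathcal H_C$: write the limit as $H_i\#E_i$ with $E_i\to0$. It remains to show that $\mathcal G$ contains every $H\ge0$.

Let $\beta\ge0$ be a radial bump of small support about a point of $P$, and let $\kappa(s)\ge0$. Then $\kappa\beta\in\mathcal G$. Indeed, Lemma~\ref{layer}(2) replaces $\kappa$ by its mean, a symplectomorphism of $P$ moves the bump to the origin, and Lemma~\ref{toric} applies.

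For compactly supported $K(s,x)$ with $K(0,\cdot)=0$, let $\exp K$ be the path whose value at $s$ is the time-one map of the autonomous Hamiltonian $K(s,\cdot)$. We identify paths with their Hamiltonians. We have just seen that $\exp K\in\mathcal G$ when $\partial_sK=\kappa\beta$. Trotter's formula
$$\exp(K_1+K_2)=\lim_{N\to\infty}\big(\exp(K_1/N)\exp(K_2/N)\big)^N$$
holds in $C^\infty$, and extends this to finite sums of such $K$. Every compactly supported nonnegative function is a $C^\infty$-limit of sums of functions $\kappa\beta$: convolve in $x$ and take Riemann sums. Hence $\exp K\in\mathcal G$ whenever $\partial_sK\ge0$.

Finally, let $H\ge0$. For fixed $s$, the left logarithmic derivative of $u\mapsto\phi^s_{uH}$ has Hamiltonian
$$K_u(s,x)=\int_0^sH(s',\phi^{s'}_{uH}x)\,ds',$$
and $\partial_sK_u\ge0$. So $\phi_H$ is the $C^\infty$-limit of the products $\prod_{i=0}^{N-1}\exp(K_{i/N}/N)$, which lie in $\mathcal G$.
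\end{proof}

\section{Thin layers}

Let $\Sigma$ be a $(2n-1)$-manifold without boundary. Let $\omega$ be a symplectic form defined near $\Sigma=\{u=0\}$ in $\Sigma\times\RR$. Let $\rho\ge0$ be a smooth compactly supported function on $\Sigma$ with $\{\rho>0\}$ connected, and put $L_\theta=\{0<u<\theta\rho\}$. We assume:
\begin{center}
$(*)$\quad every characteristic of $\Sigma$ which meets $\supp\rho$ also meets $\{\rho>0\}$.
\end{center}
Forms are compared in the $C^\infty$ topology on compact sets.

\begin{prop}\label{thin}
There are $\theta_0>0$ and a neighbourhood $\mathcal N$ of $\omega$ with the following property. For each $0<\theta<\theta_0$ and $\omega_1\in\mathcal N$ there is $\delta>0$ such that, for all $\omega'$ near $\omega_1$, any finite collection of ellipsoids of size at most $\delta$ and of total volume less than $\Vol(L_\theta,\omega')$ packs
$$\big(\{-\eps<u<\theta\rho\},\,\omega'\big)$$
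for every positive continuous function $\eps$ on $\Sigma$.
\end{prop}

\begin{proof}
The idea is to slide the layer along the characteristics into finitely many standard bumps. The central part of a bump is covered by Proposition~\ref{lens}. Its flank becomes arbitrarily thin, so we cut the flank into small cells. Each cell then borrows a small box from the central part of some bump, through a ribbon in $\{u<0\}$.

All the finite choices below persist under small changes of the form, and the resulting functions and charts depend continuously on it. The results of section~\ref{sec-sub} are uniform under such changes. This gives the uniformity in the statement, and we suppress the form from now on. A flow box in $\Sigma$ is always equipped with a Darboux chart $(s,t,x)$ in which $\Sigma=\{t=0\}$ and $t$ has the sign of $u$.

\step{Step 1: bumps.}
There are disjoint closed flow boxes $[0,1]\times\overline{2P_j}\subset\{\rho>0\}$, with $P_j$ polydiscs, such that every characteristic through $\supp\rho$ meets
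$$T^0=\textstyle\bigcup_j\{s=\frac12\}\times P_j.$$
Indeed, $(*)$ and compactness give finitely many transversals in $\{\rho>0\}$ meeting these characteristics. To make them disjoint, cover each in turn by small polydiscs, and shift these slightly along the characteristics by different amounts. Put $T=\bigcup_j\{s=\frac12\}\times\overline{2P_j}$. We call $(\frac14,\frac34)\times P_j$ the $j$-th {\em plateau}.

Let $\kappa(s)$ be a bump which is positive exactly on $(0,1)$ and equals $1$ on $[\frac14,\frac34]$. Let $\beta_j\ge0$ be toric, nonincreasing in each moment, equal to $1$ on $P_j$, and compactly supported in $2P_j$. Let $b$ be the function on $\Sigma$ whose graph is $t=c\kappa(s)\beta_j(x)$ over the $j$-th box, and which vanishes elsewhere. Here $c=c_0\theta$, with $c_0$ so small that $b\le\theta\rho/2$.

\step{Step 2: sliding.}
Choose a finite partition of unity $\chi_i$ on $\supp\rho$ with the following property. The support of $\chi_i$ lies inside a flow box $V_i$, and the part of $V_i$ over some time interval disjoint from that support lies in a plateau. We arrange that every plateau is used. Starting from $g=\theta\rho$, we remove the terms $\chi_i(\theta\rho-b)$ one at a time, as follows.

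For small $\theta$, the graphs of $g-\tau\chi_i(\theta\rho-b)$, $0\le\tau\le1$, are graphs $t=F_\tau$ over $V_i$, with $\partial_\tau F_\tau\le0$. Say that the plateau interval comes after the support; the other case is symmetric. Let $\phi_\tau$ be the holonomy of $F_\tau$ up to the start of that interval. The path $\tau\mapsto\phi_0\phi_\tau^{-1}$ is generated by a compactly supported nonnegative Hamiltonian.

Over the plateau interval, compose the flow of $F_\tau$ with this path, run up to parameter $\tau$. This raises the graph over the plateau, and makes the total holonomy independent of $\tau$. All the graphs stay in $\{u\ge0\}$. The proof of Lemma~\ref{layer}(2) now shows that the symplectomorphism type of $\{-\eps<u<g\}$ does not change.

At the end $g$ vanishes outside the boxes, and over the $j$-th box its graph is
$$t=c\kappa(s)\beta_j(x)+H_j(s,x),$$
with $H_j\ge0$ compactly supported in the plateau. Since $\{\rho>0\}$ is connected, varying the $\chi_i$ on the overlaps of their supports changes the volumes of these bumps arbitrarily, by small amounts with zero sum. After the change $(s,t)\mapsto(\int_0^s\kappa,\,t/\kappa)$ and a rescaling, each bump is a subgraph in the sense of section~3.

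\step{Step 3: choosing arcs which do not cross.}
Measure lengths along characteristics by the time of a complete vector field spanning them. Distinct points of $T$ on a characteristic are at least some $\ell_0>0$ apart. An {\em arc} is a characteristic path, run in either direction, from a point $p\in T\setminus T^0$ to a point $q\in T^0$. Fix a proper continuous function $\Psi\ge0$ on $T^0$, and let the {\em cost} of an arc be $\sqrt{\text{length}}+\Psi(q)$. The least cost of an arc from $p$ is attained, and it is continuous in $p$.

There is $\gamma>0$ such that arcs whose costs are within $\gamma$ of the least are nested, in the following sense:
\begin{quote}
If an end of one such arc $\alpha$ lies in the interior of another, $\alpha'$, then $\alpha\subset\alpha'$. In particular $\alpha$ is shorter than $\alpha'$ by at least $\ell_0$.
\end{quote}
Otherwise the four ends are distinct and interlaced (on the universal cover, if the characteristic is closed). Exchanging the two terminal points then lowers the total cost by a definite amount. This follows from strict concavity of the square root if the arcs have the same direction, and from its monotonicity if they do not. The use of a concave cost to get nesting is familiar from optimal transport~\cite{McC}.

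Cut each factor of $2P_j$ by circles and rays into small planar pieces. Include the boundary of the factor of $P_j$ among the circles, and leave the central disc uncut. The products of such pieces which lie outside $P_j$ are the {\em cells}. For each cell $B$ take an arc of least cost from one of its points, and continue it to all points of $\bar B$. This gives a {\em tube}, with holonomy $\psi_B:\bar B\to P_{j'}$ for some $j'$. If the cells are small enough, then:
\begin{itemize}
\item all these arcs have cost within $\gamma$ of the least;
\item the lengths within one tube differ by less than $\ell_0/3$;
\item a compactly supported symplectomorphism of $P_{j'}$ takes a translate of $B$ onto $\psi_B(B)$.
\end{itemize}

Order the cells by the length of the chosen arcs. By nesting, each tube is embedded, and its ends miss the interiors of the arcs of all earlier tubes. Choose disjoint closed intervals $I_B\subset(\frac14,\frac34)\setminus\{\frac12\}$, with $I_B$ on the side from which the tube of $B$ arrives, and with later intervals closer to $\frac12$. Stop the tube of $B$ at $I_B\times\psi_B(B)$. Over any given compact subsets of the open cells, both ends of each tube are now disjoint from all earlier tubes.

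\step{Step 4: ribbons.}
For each cell remove from the $j'$-th bump the box
$$D_B=\{s\in I_B,\ 0<t<a_B/|I_B|,\ x\in\psi_B(B)\},$$
where $a_B>0$ is so small that the height is less than $c/4$. Choose a Darboux chart along the tube of $B$. We require it to agree with the $j$-th chart at the start, and at the end with the $j'$-th chart, up to $\psi_B$ and a translation in $s$.

In this chart take the product of $B$ with a very thin planar strip. The strip descends from $(s,t)=(\frac12,0)$ to depth $d_B$, runs along the tube, and rises into $D_B$. Take all the depths very small, with later ones much larger than earlier ones. By Step 3 these ribbons are disjoint over the given compact subsets of the cells, and they lie in $\{u>-\eps\}$.

The ribbon joins $D_B$ to the part of the $j$-th bump over $B$. The slices of the union over $x\in B$ are nested simply connected surfaces, of area at least $a_B+c\bar\kappa\beta_j(x)$, where $\bar\kappa=\int\kappa$. By Lemma~\ref{traynor}, for the purpose of embedding compact sets we may replace the union by
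$$X_{P'}(a_B+c\bar\kappa\beta_j).$$
Here $P'$ is the polydisc whose factors have the areas of the factors of $B$, and $\beta_j$ is read as in~\eqref{annuli}. By Lemma~\ref{toric} these pieces are uniformly stable for $a_B$ in a small interval.

\step{Step 5: the central parts.}
What remains of the $j$-th bump is, after rescaling, a subgraph $X_{P_j}(c'+H_j)$ with some of the boxes $D_B$ removed. Cut it along $t=c'/2+b'$, with $b'$ small. The upper part is covered by Lemma~\ref{layer}(1) and Proposition~\ref{lens}.

Cut the lower part at the ends of the intervals $I_B$. Over $I_B$, use coordinates on $P_j$ in which $\psi_B(B)$ is a product, and cut $P_j$ into products of simply connected planar regions, one of which is $\psi_B(B)$. Let $b'$ be a linear combination of bumps, one over the interior of each resulting piece. These pieces are covered by Lemma~\ref{small}, and the coefficients in $b'$ give adjustability. So the central parts are uniformly stable.

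The volumes of the pieces of Steps 4 and 5 add up to $\Vol L_\theta$. They can be adjusted by means of the $a_B$ and the $\chi_i$. None of these pieces depends on $\eps$. The argument of Lemma~\ref{glue} completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{sec-proof}

We first remove some standard pieces from $M$, so that the rest has Euler characteristic zero. The rest is then built from round handles. We tile each round handle cobordism by two collars and one spiralling ``pillow'', and move the edge of the pillow so that $(*)$ holds. Finally we slice everything into thin layers.

We use the following theorem of Asimov~\cite{As}. Let $W$ be a compact connected manifold of dimension $d\ge4$, with $\partial W=\partial_-W\sqcup\partial_+W$ and $\chi(W)=\chi(\partial_-W)$. Then $W$ is obtained from $\partial_-W\times[0,1]$ by successively attaching round handles $S^1\times D^k\times D^l$, with $k+l=d-1$, along $S^1\times S^{k-1}\times D^l$.

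\step{Step 1: standard pieces.}
Let $A\subset\CC$ be a compact connected domain with smooth boundary. Let $h:A\to[0,1]$ be smooth, and equal to $1$ outside collars of the boundary circles. On each collar let $h$ be a concave nonincreasing function of the area coordinate, equal to $1$ near the inner side and reaching $0$ on $\partial A$ with nonzero slope. Put
$$N_A=\{(z,z')\in A\times\CC^m\mid\pi|z'|^2\le h(z)\}.$$
This domain has smooth boundary, and $\chi(N_A)=\chi(A)$.

Cut $A$ along one circle in each collar, at a place where $h=1$, and slit the central part to a disc. By Lemma~\ref{traynor}, each resulting piece of $N_A$ is $\succeq$ a convex toric domain invariant under $U(m)$. Moving the circles gives adjustability. By Propositions~\ref{dim4} and~\ref{convex}, $N_A$ is stable.

The number $\chi(A)$ can be any integer $\le1$. So we can choose at least two disjoint rescaled copies $N_i$ of such domains in Darboux charts of $M$, with $\sum\chi(N_i)=\chi(M)$. The complement $W$ of their interiors is connected. Closed manifolds of odd dimension have zero Euler characteristic, so $\chi(W)=0$, and Asimov's theorem applies with $\partial_-W=\partial N_1$.

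\step{Step 2: tiling a round handle.}
Let $W'$ be one of the resulting cobordisms, with a single round handle. Write $y=(a,b)\in\RR^k\times\RR^l$, and let $\Lambda(a,b)=(a/2,2b)$. The interior of $W'$ carries a complete flow with one closed orbit. In each time direction, every other orbit tends to this orbit or to the corresponding part of $\partial W'$. An invariant neighbourhood of the closed orbit is the part $|a||b|<\text{const}$ of
$$(\RR_v\times\RR^{2n-1})\big/\,(v+1,y)\sim(v,\Lambda y),$$
with flow $\partial_v$.

Let $\rho(y)\ge0$ be a smooth radial function which equals $1$ near $0$ and is positive exactly on a small open ball. Let $\zeta(y)$ be a smooth function of the ratio $|a|:|b|$, equal to $0$ near $\{a=0\}$ and to $1$ near $\{b=0\}$. Put $\chi_a=\zeta(1-\rho)$ and $\chi_b=(1-\zeta)(1-\rho)$. The sums in
$$F=\sum_{j\ge0}\chi_a\circ\Lambda^j-\sum_{j\ge1}\chi_b\circ\Lambda^{-j}$$
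are locally finite, and $F\circ\Lambda+1=F+\rho$. The deck translates of the graph $v=F$ are the graphs of $F_j=F\circ\Lambda^j+j$, and $F_{j+1}-F_j=\rho\circ\Lambda^j\ge0$. Hence the {\em pillow}
$$Q=\{F<v<F+\rho\}$$
embeds in $W'$. It lies close to the closed orbit if the ball is small.

On $\{a\ne0\}$ the sequence $F_j$ is locally eventually constant as $j\to-\infty$. On $\{b\ne0\}$ the same holds as $j\to+\infty$. The two limits define smooth sections of the flow, which agree on the orbits missing $\supp\rho$. After a common modification far from those orbits which meet $\supp\rho$, they extend to closed sections $S_\pm$ of all orbits tending to $\partial_\pm W'$. Up to measure zero, $W'$ is the disjoint union of $Q$ and the two {\em collars} $\partial_\pm W'\times[0,1]$ bounded by $S_\pm$.

The {\em sheets} of $Q$ are the immersed hypersurfaces $v=F+\tau\rho$, $0\le\tau\le1$. They agree to infinite order along the {\em edge} $E$, the image of the sphere $\partial\{\rho>0\}$.

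\step{Step 3: arranging $(*)$.}
We now move the tiling of $W'$ by an isotopy supported in the interior. The aim is that, on every sheet, the characteristic through each point of $E$ enters $\{\rho>0\}$.

Identify a neighbourhood of $\bar Q$ with $S^1\times D^{2n-1}$ by $(v,y)\mapsto(t,y')=(v\bmod1,\Lambda^vy)$. The pillow and its sheets are invariant under $O(k)\times O(l)$. Exchanging the names of $a$ and $b$ if necessary, assume $k\ge1$. On the quotient use the coordinates $t$, $s=|y'|$ and $r=\arctan(|b'|/|a'|)$, where $y'=(a',b')$.

If $l\ge1$, the image of $E$ in the quotient is an immersed arc from $r=0$ to $r=\pi/2$. It has one double point, which comes from the points with $|\Lambda y|=|y|$; there are no others because $j\mapsto|\Lambda^jy|^2$ is strictly convex. By equivariant isotopies we arrange the following, in order.
\begin{enumerate}
\item Near the end $r=0$ the bottom sheet is $\{t=t_0\}$, and $\{\rho>0\}$ is the side $s>s_0$. Near the end $r=\pi/2$, both $s$ and $t$ are constant on $E$.
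\item The critical points of $r$ on the arc are nondegenerate and lie away from the double point.
\item At each local maximum of $r$ on the arc, $r$ increases in the direction pointing along the sheet into $\{\rho>0\}$. At each local minimum it decreases in that direction.
\end{enumerate}
The first condition is a straightening of germs, and the second is generic. For the third, twist the normal plane of the arc near each critical point. If $l=0$, only the first sentence of condition 1 is needed.

Choose a small cap in $S^{2n-2}$ about a point with $r=0$, so that over the cap only the part of $E$ described in condition 1 appears. Let $C\subset\RR\times\CC^m$ be a smooth convex body with a flat top face, whose boundary has positive curvature wherever it is tangent to the $\RR$-direction. Choose a diffeomorphism $S^{2n-2}\to\partial C$ which extends to the balls and takes the complement of the cap into the flat face. Extend it by sending concentric spheres to the parallel hypersurfaces of $\partial C$, along the normals.

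This gives coordinates $(\tilde s,x)\in\RR\times\CC^m$ on $D^{2n-1}$. Near $E$ and outside the cone over the cap, $\tilde s-s$ is constant and $r$ is a function of $x$ alone.

Next we isotope the embedding $S^1\times D^{2n-1}\to W'$ so that $\Om$ pulls back to a small multiple of $dt\wedge d\tilde s+\omstd$. This is possible after a reflection in $x$, if one is needed for the orientation. Indeed, the core circle has a standard symplectic neighbourhood, and both of its framings occur because $\pi_1U(m)\to\pi_1SO(2m+1)$ is onto. Uniqueness of tubular neighbourhoods gives the isotopy.

We check the characteristics along $E$.
\begin{itemize}
\item Over the cap, the bottom sheet is $\{t=t_0\}$, and its characteristics are lines in the $\tilde s$-direction. The set $\{\rho>0\}$ is the {\em outside} of a body parallel to $C$. So each characteristic either crosses $E$, or is quadratically tangent to it from within $\{\rho>0\}$.
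\item Elsewhere near the ends of the arc, $E$ is open in $\{\tilde s,t=\text{const}\}$. It is therefore symplectic, and the characteristics cross it.
\item On the rest of $E$ the sheet is given by an equation $g(r(x),\tilde s,t)=0$. Its characteristics project, with nonzero velocity, to the level curves of $r$ on the surface $\{g=0\}$. These cross the arc where $r$ is not critical. At the critical points, conditions 2 and 3 make them quadratically tangent from within $\{\rho>0\}$.
\end{itemize}
These conclusions depend only on a finite jet along $E$, so they hold for all sheets.

\step{Step 4: slicing.}
Let $\rho^+$ be a function like $\rho$, positive exactly on a slightly larger ball $\Sigma$. For $0\le\tau\le1$, pull $\Om$ back to a neighbourhood of $\Sigma$ in $\Sigma\times\RR$ by
$$(y,u)\mapsto(F(y)+\tau\rho(y)+u,\;y).$$
By Step 3 all these forms satisfy $(*)$. We treat each component of a collar in the same way, with $\Sigma$ closed, $F=0$ and $\rho=\rho^+=1$; here $(*)$ is trivial. By compactness in $\tau$ there is $J$ such that Proposition~\ref{thin} applies to all these forms with $\theta=1/J$.

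Cut each pillow and each collar along the sheets $\tau=i/J$. Together with the $N_i$, these layers tile $M$ up to measure zero.

The volumes of the tiles are adjustable. Since $W$ is connected and the edges have codimension two, any two layers are joined by a chain of layers sharing open pieces of their faces. For each such shared piece, take a vector field supported near one of its points, with nonzero flux through it. For each $N_i$, take a vector field which is radial near $N_i$ in its Darboux chart. The flows of these fields give a family of diffeomorphisms $\psi_w$ close to the identity. The volumes of the images of the tiles take all nearby values with sum $\Vol M$, and each $\psi_w(N_i)$ is a rescaling of $N_i$.

It remains to make room under each layer for the ribbons. For small $\eps>0$, repeat Step 2 with $\rho_\eps=(1-\eps)\rho+\eps\rho^+$ in place of $\rho$, and apply the isotopy of Step 3. The resulting function $F_\eps$ and the sections $S_\pm$ depend smoothly on $\eps\ge0$. For $0\le i<J$, parametrize the $i$-th layer of the new pillow, or collar, by
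$$v=F_\eps+\tfrac iJ\rho_\eps+\tfrac\eps J\rho^++(1-\eps)u .$$
In these coordinates the layer is
$$\Big\{-\frac{\eps\rho^+}{(1-\eps)J}<u<\frac\rho J\Big\},$$
which has the form required in Proposition~\ref{thin}. These layers are embedded and pairwise disjoint. The pulled back forms tend to the previous ones as $\eps\to0$.

Proposition~\ref{thin} and Step 1 now give a single $\delta>0$ which serves all tiles, for all small $w$ and $\eps$. Let a collection of sufficiently small ellipsoids, of total volume less than $\Vol M$, be given. As in Lemma~\ref{glue}, divide it into groups and choose $w$ so that each group has smaller volume than the corresponding tile for $\eps=0$. For small $\eps>0$, these inequalities persist for the parts $\{0<u<\rho/J\}$ of the layers. So each group packs its tile, and Theorem~\ref{main} is proved.\qed

\section{Examples}\label{sec-ex}

Theorem~\ref{main} applies, for instance, to every connected bounded domain in $\RR^{2n}$ with smooth boundary, and to every closed connected K\"ahler manifold, whatever its K\"ahler class. For products of spheres the proof gives explicit constants. The result is an analogue in all dimensions of Biran's estimate~\cite{Bi1} for $S^2\times S^2$.

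\begin{cor}
Let $M$ be a product of $n\ge2$ spheres of arbitrary areas $\alpha_1\le\dots\le\alpha_n$. Then $M$ is $\alpha_1/84$-stable, and
$$n!\,\frac{\alpha_1\cdots\alpha_n}{\alpha_1^n}\le P_{(M,\Om)}\le\Big\lceil84^n\,n!\,\frac{\alpha_1\cdots\alpha_n}{\alpha_1^n}\Big\rceil .$$
\end{cor}

\begin{proof}
The lower bound follows from Gromov's non-squeezing theorem~\cite{Gr}. The manifold $M$ contains, with full volume, the polydisc $Y\times P'$, where $Y$ is the product of the first two discs. By Proposition~\ref{dim4}, $Y$ is $\alpha_1/8$-stable. This settles the case $n=2$.

For $n\ge3$, decompose $Y$ into equal balls of capacity between $\alpha_1/10$ and $\alpha_1/9$, and let their capacities $r_i$ vary in $[\alpha_1/12,\alpha_1/8]$. The pieces $B^4(r_i)\times P'$ are $\alpha_1/84$-stable by Proposition~\ref{convex}. They are adjustable with $\gamma=\alpha_1^n/1000$. Lemma~\ref{glue} completes the proof.
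\end{proof}

\end{document}
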